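\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{rigthm}{Rigidity Theorem}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{corI}{Corollary}
\newtheorem*{mainlem}{Main Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\WW}{\mathcal W}
\newcommand{\GG}{\mathcal G}
\newcommand{\tl}{\tilde}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Com}{\operatorname{Com}}
\newcommand{\Dom}{\operatorname{Dom}}

\begin{document}

\title{Quadratic polynomials: a priori bounds imply rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper deals with infinitely renormalizable quadratic polynomials $P_c:z\mapsto z^2+c$. We use the language of quadratic-like maps and little copies of the Mandelbrot set $M$, as in \cite{DH2,L1,McM1}.

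Let $M_1\supset M_2\supset\dots$ be the nest of all little copies containing $c$, and let $\chi_n:M_n\to M$ be the straightening homeomorphisms. The {\it combinatorial class} of $c$ is the continuum $\Com(c)=\bigcap M_n$. The parameter $c$ is {\it rigid} if $\Com(c)=\{c\}$. In that case $M$ is locally connected at $c$ (``MLC holds at $c$''). The map $P_c$ has {\it a priori bounds} if, for some $\eps>0$, every renormalization $R^nP_c$ has a fundamental annulus of modulus at least $\eps$.

Our main result is the following.

\begin{rigthm}
If an infinitely renormalizable polynomial $P_c$ has a priori bounds, then $\Com(c)=\{c\}$. In particular, the Mandelbrot set is locally connected at $c$.
\end{rigthm}

Lyubich \cite{L1} proved that two combinatorially equivalent quadratic polynomials coincide if both have a priori bounds and satisfy the secondary limbs condition. To deduce MLC at $c$ from his theorem, one has to establish bounds for {\it every} map of $\Com(c)$. This has been done for several classes of combinatorics:

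\smallskip\noindent$\bullet$ high type, under the secondary limbs condition (Lyubich \cite{L1});

\noindent$\bullet$ bounded primitive type (Kahn \cite{K}), and primitive types staying away from the main molecule (Kahn and Lyubich \cite{KL1,KL2});

\noindent$\bullet$ all bounded types (Dudko and Lyubich \cite{DL});

\noindent$\bullet$ some primitive types approaching the cusp of $M$ (Kahn and Lyubich \cite{KL3}; Kahn, Kapiamba and Lyubich \cite{KKL}).

\smallskip\noindent
The last classes violate the secondary limbs condition. The closest predecessor of our theorem is \cite[Theorem B]{KKL}: a family of prime primitive types is rigid if it has beau bounds and ``bounded puzzle Teichm\"uller diameter''. The theorem above makes no assumption on the combinatorics or on the puzzle, and it asks for bounds at the single parameter $c$.

The last point matters for real maps. Every real infinitely renormalizable $P_c$ has a priori bounds \cite{GS,LS,LY}, but the proofs say nothing about non-real points of $\Com(c)$. What was deduced from them in \cite{L1} is $\Com(c)\cap\mathbb R=\{c\}$. Adding Yoccoz's theorem \cite{H} for the parameters that are not infinitely renormalizable, we now obtain:

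\begin{corI}
The Mandelbrot set is locally connected at every point of $M\cap\mathbb R=[-2,1/4]$.
\end{corI}

Often bounds on an arbitrarily sparse set of levels suffice. Let $r_n$ be the period of $M_n$ divided by the period of $M_{n-1}$, where $M_0=M$.

\begin{thmI}
Let $P_c$ be infinitely renormalizable. Suppose that for some sequence of levels $n_k$ the copies $M_{n_k}$ are primitive and $\md (R^{n_k}P_c)\ge\eps>0$. Then $c$ is rigid in each of the following cases:

{\rm (a)} $r_{n_k+1}\to\infty$;

{\rm (b)} $\chi_{n_k}(c)$ converges to a parameter which is either not infinitely renormalizable or rigid.
\end{thmI}

One would like to assume only that $\limsup\md (R^nP_c)>0$. We do not prove this. For primitive levels, the case left open by Theorem I is the one where $\chi_{n_k}(c)$ accumulates only on counterexamples to MLC. We also prove no new a priori bounds, so the conjecture of \cite{L1} that the secondary limbs condition implies them is not addressed.

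The paper is organized as follows. In \S\ref{space} we show that a bound on the modulus of one primitive renormalization separates its little Julia sets and produces a domain with a Markov first return map. In \S\ref{reduction} we state the Main Lemma: near a parameter with a definite modulus, the inverse straightening of a primitive copy has a modulus of continuity which does not depend on the copy. Both theorems are derived from it there. In the proof of the Rigidity Theorem, bounded combinatorics is quoted from \cite{DL}, and so it rests on \cite{L1}. For unbounded combinatorics the sets $\chi_n(\Com(c))$ become small on suitable levels, and the Main Lemma applies. The Main Lemma is proved in \S\ref{return}. The Appendix lists the quoted results (A1)--(A7).

Let us comment on the origin of the method. The proof in \cite{L1} compares two given maps by going through their puzzles. Here we start from one map, change the hybrid class of its renormalization by a small surgery, and realize the result as a polynomial by an iteration on a Teichm\"uller space. The iteration, and its contraction by cancellation of quadratic differentials, go back to Thurston \cite{DH3}. Shen and Wang \cite{SW} combined surgery with Thurston's algorithm to construct primitive tunings. The Markov domain is an instance of Rivera-Letelier's nice sets \cite{RL}. For real combinatorics, related uniform control is provided by the hyperbolicity of renormalization \cite{L3}. The new ingredient is a contraction rate which depends only on the modulus of the renormalization, and not on its period or combinatorics.

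\medskip\noindent{\bf Notation and terminology.}
A quantity is {\it bounded} ({\it definite}) if it is bounded above (below) by a positive constant depending only on $\eps$. The constants $C$, and those implicit in $O(\cdot)$ and $\asymp$, are of this kind. We write qc for quasiconformal and $\D_r=\{|z|<r\}$, $\D=\D_1$. The Green function of $P_b$ is $\GG_b$, and $K(\cdot)$ denotes a filled Julia set. A {\it pull-back of order $k$} of a domain $X$ under $f$ is a component of $f^{-k}(X)$.

\section{Space between little Julia sets}\label{space}

\subsection{A nest of disks}
Let $f=P_c$, where $c$ lies in a copy $M'$ of period $p\ge2$. Suppose that the renormalization $g=f^p$ around $0$ has modulus at least $\eps$. Let $K$ be its filled Julia set and $b\in M$ its hybrid class. Take a straightening $h:\C\to\C$ with bounded dilatation as in (A6), and put
$$\Gamma=\GG_b\circ h,\qquad D^j=\{\Gamma<2^{-j}\},\quad j\ge0 .$$
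The maps $g:D^{j+1}\to D^j$ are quadratic-like. For fixed $i<j$, with constants depending also on $i$ and $j$,
\begin{equation}\label{geom}
\md(D^i\sm \overline{D^j})\asymp1,\quad \md (D^i\sm K)\asymp 1,\quad
\diam D^i\asymp\operatorname{dist}(K,\partial D^i)\asymp\diam K.
\end{equation}
Indeed, this holds for $P_b$ by compactness of $M$, and it is preserved by qc maps of bounded dilatation.

The map $f^{p-1}:f(D^1)\to D^0$ is conformal. So for $0\le k<p$ there is a univalent branch $\phi_k$ of $f^{-k}$ on $D^0$ with $\phi_k(K)=f^{p-k}(K)$. Here $\phi_0=\operatorname{id}$ and $f\circ\phi_k=\phi_{k-1}$. The sets $\phi_k(K)$ are the {\it little Julia sets}.

The first lemma is due, in a more general form, to Blokh, Levin, Oversteegen and Timorin \cite{BLOT}. We include a short proof.

\begin{lem}\label{satellite}
Let $f$ be infinitely renormalizable, and let $M'=M_n$ be a satellite copy. Then $r_n$ is bounded.
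\end{lem}

\begin{proof}
Write $p=r_ns$. The sets $\phi_{js}(K)$, $0\le j<r_n$, have a common point $\beta$, which is a repelling fixed point of $f^s$. Each $\phi_{js}$ fixes $\beta$, and $|g'(\beta)|^{-1}\le|\phi_{js}'(\beta)|\le1$. By (\ref{geom}) and the Cauchy estimate, $|g'(\beta)|$ is bounded. By the Koebe Theorem, the points $x_j=\phi_{js}(0)$ lie within distance $C\diam K$ of $\beta$, and $\phi_{js}(D^0)$ contains the disk of radius $C^{-1}\diam K$ about $x_j$.

For $i<j$ the point $x_i$ is critical for $f^{js}$, so it lies outside $\phi_{js}(D^0)$. Thus the $x_j$ are $C^{-1}\diam K$ apart, and their number is bounded.
\end{proof}

{\it In the rest of this section $M'$ is primitive}, so the little Julia sets are pairwise disjoint.

\begin{lem}\label{disjoint}
For some bounded $m_0$ the disks $\phi_k(D^{m_0})$, $0\le k<p$, are pairwise disjoint.
\end{lem}

\begin{proof}
Applying an iterate of $f$, we see that it suffices to separate $D^{m_0}$ from $\phi_k(D^{m_0})$ for $0<k<p$. Put $E^j=\phi_k(D^j)$. The map $\phi_k$ conjugates $g$ to $f^p:E^1\to E^0$.

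Suppose $z\in D^{m_0}\cap E^{m_0}$. The points $z_i=f^{ip}z$, $0\le i\le m_0-2$, lie in $D^2\cap E^2$. This set has diameter at most $\rho=\min(\diam D^2,\diam E^2)$. The annuli $D^1\sm\overline{D^2}$ and $E^1\sm\overline{E^2}$ have definite moduli, so $D^1\cap E^1$ contains the disk of radius $\rho/C$ about each $z_i$. Hence, if $m_0$ exceeds some bounded number, two points $z_i$ and $z_{i+j}$, $j\geq1$, lie in one component $Z$ of $D^1\cap E^1$.

Let $Z'$ be the pull-back of $Z$ of order $jp$ containing $z_i$. Then $Z'\subset D^{1+j}\cap E^{1+j}$, and therefore $Z'\Subset Z$. Since $f^{jp}:Z'\to Z$ is proper, some point never leaves $Z'$ under $f^{jp}$. This point belongs to both $K$ and $\phi_k(K)$, a contradiction.
\end{proof}

From now on we multiply $\Gamma$ by $2^{m_0}$ and renumber the disks accordingly. Thus (\ref{geom}) still holds, and {\it the disks $\phi_k(D^0)$ are pairwise disjoint}.

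Let $X$ be a domain with $K\subset X\subset D^0$. The sets $g^{-j}(X)\subset D^j$ are connected, since $K$ is connected and completely invariant. We call them the {\it central} pull-backs of $X$. If a pull-back of $X$ of order $k$ meets $K$, then $f^k(K)$ meets $D^0$, so $p$ divides $k$ and the pull-back is central. Thus {\it non-central pull-backs are disjoint from $K$}. In particular they do not contain $0$.

\subsection{A nice domain}

\begin{lem}\label{nice}
There exist a bounded integer $m\ge2$ and a domain $\hat V$, $D^m\subset\hat V\subset D^1$, which contains each of its own pull-backs that it meets.
\end{lem}

\begin{proof}
We first choose $m$ so that
\begin{equation}\label{star}
\text{every pull-back of $D^1$ which meets $D^m$ is contained in $D^1$.}
\end{equation}
This is clear for central pull-backs. Let $Y$ be a non-central one, and let $s\ge1$ be minimal such that $f^s(Y)$ is central. Let $Z$ be the pull-back of $D^0$ of order $s$ containing $Y$. If $f^i(Z)$ were central for some $i<s$, then so would be $f^i(Y)$. Hence $f^s:Z\to D^0$ is conformal and $Z\cap K=\emptyset$.

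Since $f^s(Y)\subset D^1$, the set $Y$ has bounded hyperbolic diameter in $Z$. So does $h(Y)$ in $h(Z)$, where $\GG_b$ is positive and harmonic. Harnack's inequality gives $\sup_Y\Gamma\le C\inf_Y\Gamma$, and (\ref{star}) follows for a bounded $m$.

Let $X_n$ be the component of $\bigcup_{0\le k\le n}f^{-k}(D^m)$ containing $D^m$. We show by induction that $X_n\subset D^1$. A point of $X_n\sm D^m$ lies in a component $L$ of $\bigcup_{1\le k\le n}f^{-k}(D^m)$, and $L$ meets $D^m$. Let $k\ge1$ be minimal such that $L$ meets $f^{-k}(D^m)$. Then $f^k(L)\subset X_{n-k}\subset D^1$. So $L$ lies in a pull-back of $D^1$ which meets $D^m$, and $L\subset D^1$ by (\ref{star}).

The domain $\hat V=\bigcup X_n$ is a component of $\bigcup_{k\ge0}f^{-k}(D^m)$. Each of its pull-backs is a connected subset of this union. The lemma follows.
\end{proof}

Consequently, if two pull-backs of $\hat V$ meet, then the one of higher order lies in the other. Put
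$$V=g^{-(m+1)}(\hat V),\qquad U=g^{-1}(V),\qquad \Delta=D^{2m+3},\qquad \Delta'=D^{2m+4}.$$
Then
\begin{equation}\label{nest}
\Delta'\Subset\Delta\Subset U\subset V\subset D^{m+2}\Subset D^{m+1}\Subset D^m\subset\hat V .
\end{equation}
We will not need $V$ to be simply connected or to have a regular boundary.

\subsection{Entry domains}
Suppose that $k\ge1$ is the first positive time at which the orbit of $z$ visits $V$. The pull-back $W\ni z$ of $V$ of order $k$ is called an {\it entry domain}, and we write $k=k_W$. By the nesting property, all points of $W$ have the same entry time. The entry domains are pairwise disjoint, and each of them is contained in $V$ or disjoint from it. One of them is $U$, with $k_U=p$. Let $\WW$ be the family of all other entry domains contained in $V$.

\begin{lem}\label{entry}
For $W\in\WW$ the map $f^{k_W}:W\to V$ is conformal, and its inverse $\phi_W$ extends univalently to $D^0$. Moreover,
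$$\phi_W(D^m)\subset V\sm U,\qquad f^j(\phi_W(D^m))\cap V=\emptyset\quad\text{for }0<j<k_W.$$
\end{lem}

\begin{proof}
Let $X$ be $D^0$ or $\hat V$. For $0\le j<k_W$, let $X_j$ be the pull-back of $X$ of order $k_W-j$ containing $f^j(W)$. If $X_j$ were central, then $f^j(W)$ would be a central pull-back of $V$ of positive order, and so would lie in $U$. This is impossible. Hence $0\notin X_j$.

For $X=D^0$ this gives the univalent extension. For $X=\hat V$ it shows that $X_j$ contains neither $U$ nor $V$. So for each of these two domains, $X_j$ lies in it or is disjoint from it. Since $X_j\supset f^j(W)$, we get $X_0\subset V\sm U$ and $X_j\cap V=\emptyset$ for $j>0$. It remains to recall that $D^m\subset\hat V$.
\end{proof}

\section{Rigidity: reduction to the Main Lemma}\label{reduction}

\subsection{A criterion}

\begin{mainlem}
For any $\eps>0$ and $\eta>0$ there is a $\delta>0$ with the following property. Let $M'$ be a primitive copy, of any period, with straightening $\chi:M'\to M$. Let $c\in M'$ be a parameter for which the corresponding renormalization has modulus at least $\eps$. Then for every $\tl c\in M'$,
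$$|\chi(\tl c)-\chi(c)|<\delta\quad\Longrightarrow\quad|\tl c-c|<\eta .$$
\end{mainlem}

Nothing is assumed about the geometry of $P_{\tl c}$. We postpone the proof to \S\ref{return}.

\begin{lem}\label{criterion}
Let $P_c$ be infinitely renormalizable. Suppose that the copies $M_{n_k}$ are primitive, that $\md(R^{n_k}P_c)\ge\eps$, and that $\diam\chi_{n_k}(\Com(c))\to0$. Then $c$ is rigid.
\end{lem}

\begin{proof}
Let $\tl c\in\Com(c)$ and $\eta>0$. For large $k$ the Main Lemma applies to $M'=M_{n_k}$ and gives $|\tl c-c|<\eta$.
\end{proof}

\subsection{Maximal copies shrink}
The next statement is a consequence of Yoccoz's theorem and the Decoration Theorem.

\begin{lem}\label{shrink}
If $N^1,N^2,\dots$ are distinct maximal copies, then $\diam N^k\to0$.
\end{lem}

\begin{proof}
Otherwise we may assume that the $N^k$ converge in the Hausdorff metric to a continuum $L\subset M$ with more than one point.

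Suppose that some $x\in L$ is not infinitely renormalizable. By (A3), a separation line separates $x$ from another point of $L$. This line meets $N^k$ for all large $k$. But a separation line meets only finitely many maximal copies. Indeed, apart from at most two points, its intersection with $M$ lies in one hyperbolic component, which is either the main one or a subset of one maximal copy.

So $L$ is covered by the maximal copies, which form a countable family of disjoint compact sets. By Sierpi\'nski's theorem $L$ lies in one of them, $N$. For large $k$ the copy $N^k$ lies in a component $C_k$ of $M\sm N$. The diameters of the $C_k$ stay away from $0$. So by (A4) some component $C_*$ occurs infinitely often. Then $L\subset N\cap\overline{C_*}$, which is a single point by (A4).
\end{proof}

\subsection{Proof of the Rigidity Theorem}
Let $N_n=\chi_{n-1}(M_n)$. This is a maximal copy of period $r_n$, and it is primitive exactly when $M_n$ is. With the notation $N*X=\chi_N^{-1}(X)$ for tuning,
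$$\chi_n(M_j)=N_{n+1}*\dots*N_j\qquad(n<j).$$

If the $r_n$ are bounded, then $c$ is rigid by (A5). Otherwise choose levels $j_k$ such that $r_{j_k}$ increases strictly to infinity. By Lemma \ref{satellite} we may assume that all these levels are primitive. For $k\ge2$ let $n_k$ be the last primitive level before $j_k$. Then
$$\chi_{n_k}(\Com(c))\subset (N_{n_k+1}*\dots*N_{j_k-1})*N_{j_k}.$$
The factors in parentheses, if there are any, are satellite. By Lemma \ref{satellite} they belong to a fixed finite family. After passing to a subsequence we are in one of two cases.

\smallskip{\it Case (i): the word in parentheses does not depend on $k$.} Then the right-hand side is the image of $N_{j_k}$ under a fixed homeomorphism defined on $M$. Its diameter tends to $0$ by Lemma \ref{shrink}.

\smallskip{\it Case (ii): the lengths of the words tend to infinity, and the words converge letter by letter to an infinite word $A_1A_2\dots$} The nest of copies $A_1*\dots*A_i$ has bounded type, so it shrinks to a point by (A5). For each $i$, the right-hand side lies in $A_1*\dots*A_i$ for all large $k$. Again its diameter tends to $0$.

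\smallskip
In both cases $c$ is rigid by Lemma \ref{criterion}. Local connectivity follows from (A3). \qed

\subsection{Proof of Theorem I}
We check that the continua $L_k=\chi_{n_k}(\Com(c))$ shrink, and apply Lemma \ref{criterion}. In case (a) this follows from Lemma \ref{shrink}, since $L_k\subset N_{n_k+1}$.

In case (b) let $x=\lim\chi_{n_k}(c)$. If the $L_k$ do not shrink, then along a subsequence some points $y_k\in L_k$ converge to a point $y\ne x$. By (A3) a separation line separates $x$ from $y$, so it meets $L_k$ for large $k$ in this subsequence. But $L_k$ consists of infinitely renormalizable parameters, and a separation line contains none. \qed

\section{Through the return map}\label{return}

This section proves the Main Lemma. We keep the notation of \S\ref{space}, with $M'$ primitive and $b=\chi(c)$. Put $\tl b=\chi(\tl c)$.

\subsection{Changing the hybrid class}

\begin{lem}\label{surgery}
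For every $\sigma>0$ there is a $\delta=\delta(\eps,\sigma)>0$ such that, if $\tl b\in M$ and $|\tl b-b|<\delta$, then there is a double branched covering $\tl g:\Delta'\to\Delta$ with the following properties.

{\rm (i)} $\tl g=g$ near $\partial\Delta'$.

{\rm (ii)} Near its set $\tl K$ of non-escaping points, $\tl g$ is a quadratic-like map of hybrid class $\tl b$.

{\rm (iii)} All iterates of $\tl g$ are $e^\sigma$-quasiregular.

{\rm (iv)} There is an $e^\sigma$-qc homeomorphism $\iota:\Delta\sm K\to\Delta\sm\tl K$ which is the identity on $\Delta\sm\Delta'$ and conjugates $g$ to $\tl g$.
\end{lem}

\begin{proof}
Property (iv) follows from (i)--(iii) by lifting the identity map of $\Delta\sm\Delta'$ successively to the preimages of this annulus.

Suppose that (i)--(iii) cannot be achieved for a sequence of data $g_n,h_n,b_n,\tl b_n$ with $\tl b_n-b_n\to0$. After rescaling and passing to a subsequence, $b_n\to b$ and the $h_n$ converge to a qc map $h$. Then the $g_n$ converge to a quadratic-like map $G=h^{-1}\circ P_b\circ h$. Its hybrid class is $b$, by (A6).

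We claim that there are quadratic-like maps $G_n$ of class $\tl b_n$ which converge to $G$ uniformly near $K(G)$. (This is the continuity of mating; compare \cite[\S4]{L2}.) Let $B_n:\C\sm K(P_b)\to\C\sm K(P_{\tl b_n})$ be the B\"ottcher conjugacy. It tends to the identity locally uniformly. Take the conformal structure which is standard on $K(P_{\tl b_n})$ and, outside this set, is the push-forward of the standard one by $B_n\circ h$. Straighten it by a qc map $w_n$ fixing $0$ and $1$. Then $w_n\circ P_{\tl b_n}\circ w_n^{-1}$ restricts to a quadratic-like map of class $\tl b_n$, and $w_n\circ B_n\circ h$ is conformal off $K(G)$.

Along a subsequence $w_n\to w$, and these quadratic-like maps converge to $G_\infty=w\circ P_b\circ w^{-1}$. By (A6), $G_\infty$ has class $b$. The conjugacy $w\circ h$ between $G$ and $G_\infty$ is conformal off $K(G)$. So by (A6) the two maps are conformally conjugate near their filled Julia sets. Transporting the approximating maps by this conjugacy proves the claim.

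Let $\Gamma$ be the limit of the functions $\Gamma_n$, so that $\Gamma\circ G=2\Gamma$. Fix $a>0$ so small that the disk $\{\Gamma\le2a\}$ lies compactly in the limit of the disks $\Delta'_n$, and in the region where $G_n\to G$. Let $\xi$ be a smooth function equal to $1$ on $\{\Gamma\le1.1a\}$ and to $0$ on $\{\Gamma\ge1.9a\}$. Put
$$\tl g_n=g_n+\xi\,(G_n-g_n).$$
This map is holomorphic off the annulus $\{1.1a\le\Gamma\le1.9a\}$. On this annulus $G'\ne0$ and $\tl g_n\to G$ in $C^1$, so the dilatation of $\tl g_n$ tends to $1$. Also $\Gamma\circ\tl g_n=2\Gamma+o(1)$ uniformly. Hence for large $n$ an orbit visits the annulus at most once, and every orbit which reaches $\{\Gamma\geq 1.1a\}$ escapes. So $\tl g_n$ satisfies (i)--(iii), a contradiction.
\end{proof}

Fix such a $\tl g$, with $\sigma\le1$ to be chosen later. Extend it by $g$ to a double branched covering $\tl g:U\to V$. Every point of $V\sm\tl K$ lands in $V\sm U$ after finitely many iterates of $\tl g$.

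\subsection{The pull-back operator}
Define the {\it return map} $T$ by
$$T=f^{k_W}\circ\tl g^{\,j}\quad\text{on }\tl g^{-j}(W),\qquad W\in\WW,\ j\ge0 .$$
Note that $T\circ\tl g=T$ on $U$, both sides being defined on the same set. The disk $\phi_W(D^m)\subset V\sm U$ contains no critical values of $\tl g^{\,j}$. Hence $T$ maps each component of $\Dom T$ homeomorphically onto $V$, and the inverse branch extends to an $e^\sigma$-qc embedding of $D^m$.

We use the terminology of (A7). For a conformal structure $\mu$ on $V$, define a new structure $\Phi\mu$ on $V$ as follows:

\smallskip\noindent$\bullet$ it equals $(f^{k_W})^*\mu$ on each $W\in\WW$, and it is standard on the rest of $V\sm U$;

\noindent$\bullet$ it is standard on $\tl K$;

\noindent$\bullet$ on $U\sm\tl K$ it is determined by invariance under $\tl g$.

\smallskip\noindent
Thus $\Phi\mu$ is invariant under $\tl g:U\to V$. It equals $T^*\mu$ on $\Dom T$ and is independent of $\mu$ elsewhere. Writing $0$ for the standard structure, we have
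\begin{equation}\label{lip}
d_\infty(\Phi\mu,\Phi\mu')\le d_\infty(\mu,\mu'),\qquad d_\infty(0,\Phi 0)\le\sigma .
\end{equation}

\begin{lem}\label{lift}
Let $\psi$ be a trivial map of $V$. Define $\Psi=T^{-1}\circ\psi\circ T$ on each component from some collection of components of $\Dom T$, and $\Psi=\operatorname{id}$ elsewhere. Then $\Psi$ is trivial, and there is an isotopy from $\Psi$ to the identity supported on these components. Moreover, $\Phi$ descends to a $1$-Lipschitz self-map of the Teichm\"uller space of $V$.
\end{lem}

\begin{proof}
For one component, $\Psi$ is a qc map of the plane, because the inverse branch of $T$ extends to $D^m\Supset V$. Its dilatation has a bound independent of the component. The supports are disjoint, so the same bound holds for finite collections, and by compactness of qc maps for all collections.

Apply this to a uniformly qc isotopy $\psi_t$. We obtain uniformly qc maps $\Psi_t$ which depend continuously on $t$ at each point. So they form an isotopy.

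If the collection consists of all components, then $\Phi(\psi^*\mu)=\Psi^*(\Phi\mu)$. Here we use that the derivative of $\Psi$ is the identity almost everywhere off $\Dom T$. The last assertion now follows from (\ref{lip}).
\end{proof}

We will also spread a structure $\mu$ on $V$ over the whole plane. Let $\bar\mu$ equal $\mu$ on $V$, equal $(f^{k_W})^*\mu$ on each entry domain $W$ outside $V$, and be standard elsewhere. By Lemma \ref{entry}, for $W\in\WW$ and $z\in D^m$ the orbit of $\phi_W(z)$ starts in $V\sm U$ and makes no further visit to $V$ before it arrives at $z$. Therefore
\begin{equation}\label{conf}
\phi_W:(D^m,\bar\mu)\to(V\sm U,\Phi\mu)\quad\text{is a conformal embedding.}
\end{equation}

\subsection{Cancellation}

\begin{lem}\label{cancel}
For every $A>1$ there is a $\kappa>0$ with the following property. Let $G:Z'\to Z$ be a quadratic-like map with connected Julia set, and let $q$ be a holomorphic quadratic differential on $Z$. Suppose that
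$$\md(Z\sm\overline{Z'})\ge A^{-1},\quad\md(Z\sm K(G))\le A,\quad\int_Z|q|\le A,\quad\int_{Z'}|q|\ge A^{-1}.$$
Then for some $j\ge1$,
$$\int_Z|G^j_*q|\le\int_{G^{-j}(Z)}|q|-\kappa .$$
\end{lem}

\begin{proof}
Suppose that this fails for a sequence $(G_n,q_n)$ with $\kappa_n\to0$. Normalize so that $Z=\D$ and the critical point is $0$. Then $Z_n'\subset\D_r$ for some fixed $r<1$. The diameters of the $K(G_n)$ and the moduli of the $Z'_n\sm K(G_n)$ are bounded below. So the Riemann maps of $(Z_n',0)$ form a compact family. Passing to a subsequence, we obtain a limit quadratic-like map $G:Z'\to\D$ with connected Julia set, and a limit holomorphic differential $q\not\equiv0$.

Fix $j$. The difference of the two integrals in the statement is the integral over $\D$ of the non-negative quantity $\sum|\zeta^*q|-|\sum\zeta^*q|$, where $\zeta$ runs over the branches of $G^{-j}$. By Fatou's lemma this quantity vanishes for the limit pair. So at each point the terms $\zeta^*q$ have a common argument. Hence the meromorphic function $q/(G^j)^*G^j_*q$ on the disk $G^{-j}(\D)$ is real, and therefore constant. We conclude that $q=(G^j)^*u_j$ for some meromorphic differential $u_j$ on $\D$.

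Let $d\ge0$ be the number of zeros of $q$ on $K(G)$, and let $d_j$ be the number of zeros minus the number of poles of $u_j$ there, all counted with multiplicity. The set $K(G)$ is completely invariant and contains all $2^j-1$ critical points of $G^j$. Hence
$$d=2^jd_j+2(2^j-1),\qquad\text{that is,}\qquad d+2=2^j(d_j+2).$$
So the positive integer $d+2$ is divisible by $2^j$ for every $j$, which is absurd.
\end{proof}

\subsection{Uniform contraction}
Summation over the inverse branches of $T$ defines the push-forward
$$T_*:\QQ(V,\Phi\mu)\to\QQ(V,\mu).$$
It does not increase the $L^1$ norm, even on measurable differentials. The next lemma is the central estimate. The first application of $T_*$ sends the unit ball into a normal family, and the second produces cancellation.

\begin{lem}\label{contraction}
There is a $\lambda=\lambda(\eps)<1$ such that, if $d_\infty(0,\mu)\le2$, then
$$\|T_*T_*q\|\le\lambda\|q\|\qquad\text{for all }q\in\QQ(V,\Phi^2\mu).$$
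\end{lem}

\begin{proof}
Put $\mu_j=\Phi^j\mu$. By (\ref{lip}), $d_\infty(0,\mu_j)\le4$ for $j=1,2$. Let $\|q\|=1$ and $q_1=T_*q\in\QQ(V,\mu_1)$.

\smallskip{\it Step 1: $q_1$ extends to a $\bar\mu_1$-holomorphic differential on $D^{m+1}$, and $\int_{D^{m+1}}|q_1|\le C$.}

Let $\Omega$ be the interior of $V\sm U$. The sets $\tl g^{-j}(\Omega)$ are pairwise disjoint. So $u=\sum_{j\ge0}\tl g^{\,j}_*q$ is a $\mu_2$-holomorphic differential on $\Omega$ with $\int_\Omega|u|\le1$. We have
$$q_1=\sum_{W\in\WW}\phi_W^*u .$$
By (\ref{conf}), each term is $\bar\mu_1$-holomorphic on $D^m$. It is therefore enough to show that
\begin{equation}\label{sum}
\sum_{W\in\WW}\int_{\phi_W(D^{m+1})}|u|\le C .
\end{equation}

Straighten $\bar\mu_1$ on the source of the maps $\phi_W$, and $\mu_2$ on their target, by qc maps of the plane of bounded dilatation. We keep the same notation in the new coordinates. Now $u$ is a holomorphic function, the $\phi_W:D^m\to\Omega$ are univalent, and (\ref{geom}) still holds for the disks in the source. Since $V\supset\Delta$, the Koebe Theorem gives
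$$\area\phi_W(D^{m+1})\le C\area W .$$
It also shows that $\phi_W(D^{m+1})$ has bounded diameter, say at most $L$, in the quasi-hyperbolic metric $|dz|/\operatorname{dist}(z,\partial\Omega)$.

Let $u^*(z)$ be the supremum of $|u|$ over the closed quasi-hyperbolic ball of radius $L$ about $z$. Then the $W$-th term of (\ref{sum}) is at most $C\int_Wu^*$. The domains $W$ are disjoint, so the sum is at most $C\int_\Omega u^*$.

Finally, $\int_\Omega u^*\le C\int_\Omega|u|$. To see this, decompose $\Omega$ into Whitney squares. Only boundedly many squares lie within quasi-hyperbolic distance $L$ of a given one, and they have comparable sizes. For each square $I$ the mean value inequality gives $\area(I)\sup_I|u|\le C\int_{I'}|u|$, where $I'$ is $I$ slightly enlarged. The squares $I'$ have bounded overlap. This proves (\ref{sum}).

\smallskip{\it Step 2: a definite part of the mass of $q_1$ cancels.}

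If $\int_V|q_1|\le1/2$, there is nothing to prove. Otherwise uniformize $(D^{m+1},\bar\mu_1)$ by $\D$, sending $0$ to $0$. By (\ref{geom}) and (\ref{nest}), $V$ goes into a disk $\D_r$ with $1-r$ definite, and the image of $\Delta'$ contains a disk of definite radius about $0$. By Step 1, $q_1$ belongs to a normal family depending only on $\eps$, no limit of which vanishes identically. Hence $\int_{\Delta'}|q_1|$ is definite.

In the structure $\mu_1$ the map $\tl g:\Delta'\to\Delta$ is quadratic-like. It satisfies the two moduli conditions of Lemma \ref{cancel} with a bounded $A$, by (\ref{geom}) and Lemma \ref{surgery}(iv). So for some $j$, with $Z_j=\tl g^{-j}(\Delta)$ and a definite $\kappa$,
$$\|\tl g^{\,j}_*(q_1|Z_j)\|\le\int_{Z_j}|q_1|-\kappa .$$
Since $T=T\circ\tl g^{\,j}$ on $Z_j$, we obtain
$$\|T_*q_1\|\le\int_{V\sm Z_j}|q_1|+\|\tl g^{\,j}_*(q_1|Z_j)\|\le1-\kappa .$$
So we can take $\lambda=\max(1/2,1-\kappa)$.
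\end{proof}

\begin{lem}\label{fixed}
If $\sigma\le\sigma_0(\eps)$, then there are a structure $\mu$ on $V$ and a trivial map $\psi$ such that
$$\Phi\mu=\psi^*\mu,\qquad d_\infty(0,\mu)=O(\sigma).$$
\end{lem}

\begin{proof}
Let $d_\infty(0,\mu)\le2$ and $d=d_\infty(\mu,\mu')\le1$. Let $\nu$ be the Beltrami differential of $\mu'$ relative to $\mu$, so that $\|\nu\|_\infty\le d/2$. The Beltrami differential of $\Phi^2\mu'$ relative to $\Phi^2\mu$ is $T^*T^*\nu$, where pull-backs are extended by zero off $\Dom T$. For $q\in\QQ(V,\Phi^2\mu)$ with $\|q\|=1$, Lemma \ref{contraction} gives
$$\Bigl|\int (T^*T^*\nu)\,q\Bigr|=\Bigl|\int\nu\,T_*T_*q\Bigr|\le\lambda d/2 .$$
By (\ref{RS}), $d_T(\Phi^2\mu,\Phi^2\mu')\le\lambda d+O(d^2)$.

Put $\lambda'=(1+\lambda)/2$. It follows that, for a definite $d_0$ and any points $\tau,\tau'$ of the Teichm\"uller space with $d_T(0,\tau)<2$ and $d_T(\tau,\tau')<d_0$,
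$$d_T(\Phi^2\tau,\Phi^2\tau')\le\lambda'\,d_T(\tau,\tau').$$
Let $\sigma<\min(d_0,(1-\lambda')/2)$ and $\tau_j=\Phi^j0$. By (\ref{lip}), Lemma \ref{lift} and induction,
$$d_T(\tau_j,\tau_{j+1})\le\sigma(\lambda')^{\lfloor j/2\rfloor},\qquad d_T(0,\tau_j)\le\frac{2\sigma}{1-\lambda'}<1 .$$
So the $\tau_j$ converge to a fixed point of $\Phi$ at distance $O(\sigma)$ from $0$. Take a nearly extremal representative $\mu$ of it.
\end{proof}

\subsection{The new polynomial}\label{polynomial}
Take $\mu$ and $\psi$ from Lemma \ref{fixed}, and let $\mu_1=\Phi\mu=\psi^*\mu$. Let $\Psi$ be the map of Lemma \ref{lift} for the collection $\WW$. Define quasiregular maps of degree two by
$$F_0=\begin{cases}\phi_{p-1}\circ\tl g&\text{on }\Delta',\\ f&\text{on }\C\sm\Delta',\end{cases}\qquad\qquad F=F_0\circ\Psi^{-1}.$$
Then $F=f$ outside $V$, and $F^p=\tl g$ on $\Delta'$.

The structure $\omega=\bar\mu_1$ is $F$-invariant. Indeed:

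\smallskip\noindent$\bullet$ Outside $V$ this holds by the definition of $\bar\mu_1$.

\noindent$\bullet$ On $U$ we have $F=\phi_{p-1}\circ\tl g$, and $\phi_{p-1}(V)$ is an entry domain with time $p-1$. So $F^*\omega=\tl g^*\mu_1=\mu_1$.

\noindent$\bullet$ On $W\in\WW$ we have $F^*\omega=(f^{k_W}\circ\Psi^{-1})^*\mu_1=(\psi^{-1}\circ f^{k_W})^*\psi^*\mu=(f^{k_W})^*\mu=\mu_1$.

\noindent$\bullet$ The remaining points of $V$ never return to $V$. At almost all of them $\omega$ and $F^*\omega$ are both standard.

\smallskip
By (\ref{geom}), $D^0\subset\D_\varrho$ for some bounded $\varrho\ge4$. The set $\mathcal O=\{|z|>\varrho\}$ is forward invariant and misses $V$, so $\omega$ is standard there. Let $H(z)=z+a/z+\dots$ be the qc map which straightens $\omega$. Then $\tl f=H\circ F\circ H^{-1}$ is a quadratic polynomial. Comparing expansions at infinity, we find $\tl f=P_{c'}$ with $c'=c-2a$.

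The Beltrami coefficient of $H$ is supported in $\overline{\D}_\varrho$ and has norm $k=O(\sigma)$. Multiply it by $t/k$, $t\in\D$. The resulting coefficient $a(t)$ is holomorphic in $t$, vanishes at $0$, and is bounded by $\varrho^2$ by the Area Theorem. The Schwarz Lemma gives $|a|\le\varrho^2k$. Thus
\begin{equation}\label{close}
|c'-c|=O(\sigma).
\end{equation}

The map $\tl f^p:H(\Delta')\to H(\Delta)$ is quadratic-like. Its hybrid class is $\tl b$, since $\omega$ is standard on $\tl K$. Its little Julia sets $H(\phi_k(\tl K))$ are pairwise disjoint. By (A1), $c'$ lies in a primitive copy $M''$ of period $p$, and $\chi_{M''}(c')=\tl b$.

\subsection{The copy has not changed}

\begin{lem}\label{same}
$M''=M'$.
\end{lem}

\begin{proof}
Let $\gamma$ be an external ray of $f$ which is fixed by $f^p$ and lands on $K$. By (A2), it suffices to show that the ray $\tl\gamma$ of $\tl f$ with the same angle lands on $H(\tl K)$. Put
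$$S=\C\sm\bigcup_k\phi_k(K),\qquad\tl S=\C\sm\bigcup_k\phi_k(\tl K),\qquad\DD=\bigcup_k\phi_k(\Delta).$$
The maps $f:f^{-1}S\to S$ and $F:F^{-1}\tl S\to\tl S$ are unbranched coverings, and $f^{-1}S\subset S$, $F^{-1}\tl S\subset\tl S$. Define a homeomorphism $\iota_0:S\to\tl S$ as $\phi_k\circ\iota\circ\phi_k^{-1}$ on $\phi_k(\Delta\sm K)$, and as the identity outside $\DD$.

The disks $-\phi_k(\Delta)$, $0<k<p$, are disjoint from $\DD$. Outside these disks, $F_0\circ\iota_0=\iota_0\circ f$ on $f^{-1}S$. Define $\iota_0'$ on $f^{-1}S$ as $-\iota_0(-z)$ on these disks, and as $\iota_0$ elsewhere. Put $\iota_1=\Psi\circ\iota_0'$. Then $F\circ\iota_1=\iota_0\circ f$.

As maps $f^{-1}S\to\tl S$, $\iota_0$ and $\iota_1$ are homotopic by a homotopy which is stationary on $\DD\cup\mathcal O$. Indeed, first deform $\iota_0$ to $\iota'_0$ inside the above disks. Then use the isotopy from Lemma \ref{lift}, which is supported on the domains $W\in\WW$, away from $\DD\cup\mathcal O$. Lifting this homotopy repeatedly, we get maps $\iota_j:f^{-j}S\to\tl S$ such that
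\begin{equation}\label{lifts}
F\circ\iota_{j+1}=\iota_j\circ f,\qquad\iota_{j+1}(z)=\iota_j(z)\ \text{ whenever }f^jz\in\DD\cup\mathcal O .
\end{equation}

Parametrize both rays by the potential. Choose $s<t$ so that $\gamma(0,s]\subset\Delta'$ and $\gamma[t,\infty)\subset\mathcal O$. Put $s_n=2^{-np}s$ and $t_n=2^{-np}t$. The orbit of $\gamma(s_n)$ stays in $\DD$ up to time $np$. So by (\ref{lifts}) the points
$$x_n=H(\iota_{np}(\gamma(s_n)))=H(\iota_0(\gamma(s_n)))$$
tend to $H(\tl K)$.

On $\mathcal O$ all the $\iota_j$ are the identity, and $H$ is the B\"ottcher conjugacy. Hence the curve $H(\iota_{np}(\gamma[t_n,\infty)))$ is a lift of $\tl\gamma[t,\infty)$ under $\tl f^{np}$, and it agrees with $\tl\gamma$ near infinity. Therefore $H(\iota_{np}(\gamma(t_n)))=\tl\gamma(t_n)$.

Thus $x_n$ is joined to $\tl\gamma(t_n)$ by a lift, under $\tl f^{np}$, of the fixed compact arc $H(\iota_0(\gamma[s,t]))\subset H(\tl S)$. Replace this arc by a homotopic smooth one. Lifting does not increase hyperbolic length in $H(\tl S)$. So the hyperbolic distance from $x_n$ to $\tl\gamma(t_n)$ is bounded independently of $n$. As $x_n$ tends to the boundary continuum $H(\tl K)$, so does $\tl\gamma(t_n)$. A periodic ray lands, so $\tl\gamma$ lands on $H(\tl K)$.
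\end{proof}

\subsection{Proof of the Main Lemma}
Given $\eps$ and $\eta$, choose $\sigma\le\min(1,\sigma_0(\eps))$ so small that (\ref{close}) yields $|c'-c|<\eta$. Take $\delta=\delta(\eps,\sigma)$ from Lemma \ref{surgery}. Suppose that $|\chi(\tl c)-\chi(c)|<\delta$. By \S\ref{polynomial} and Lemma \ref{same}, there is a parameter $c'\in M'$ with $\chi(c')=\chi(\tl c)$ and $|c'-c|<\eta$. Since $\chi$ is injective on $M'$, we have $c'=\tl c$. \qed

\smallskip
This completes the proofs of the Rigidity Theorem and of Theorem I.

\section{Appendix: quoted results}

\noindent{\bf (A1) Little copies} \cite{DH2,L2,Mi}. For each copy $M'$, straightening is a homeomorphism $M'\to M$. It takes the copies strictly inside $M'$ to copies, and preserves their being primitive or satellite. Distinct maximal copies are disjoint, and there are finitely many copies of each period. The primitive copies of period $p$ consist of exactly those $c$ for which $P_c^p$ has a quadratic-like restriction around $0$ with connected Julia set and with $p$ pairwise disjoint little Julia sets. For a maximal satellite copy, all the little Julia sets contain the $\alpha$-fixed point.

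\smallskip\noindent{\bf (A2) Rays} \cite{DH1,Mi}. Let $c$ lie in a primitive copy $M'$ of period $p$. Exactly two rays fixed by $P_c^p$ land on the little Julia set containing the critical value. Their angles are those of the two parameter rays landing at the root of $M'$. In particular, either angle determines $M'$.

\smallskip\noindent{\bf (A3) Separation} (Yoccoz; see \cite{H,Sch}). A {\it separation line} consists of two rational parameter rays with their landing points, which either coincide or are joined by an arc in one hyperbolic component. Let $x\in M$ be either not infinitely renormalizable or rigid. Then $x$ is separated from any other point of $M$ by a separation line, and $M$ is locally connected at $x$.

\smallskip\noindent{\bf (A4) Decoration Theorem} (Dudko \cite{Du}; Petersen and Roesch \cite{PR}). For any copy $N$ and any $\eta>0$, only finitely many components of $M\sm N$ have diameter at least $\eta$. We also use the classical fact that each component is cut off from $N$ by two rational rays landing at one point of $N$, so that its closure meets $N$ in at most one point.

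\smallskip\noindent{\bf (A5) Bounded type} (Dudko and Lyubich \cite[Theorems A and B]{DL}, using \cite{L1}). A nest of copies with bounded relative periods shrinks to a point.

\smallskip\noindent{\bf (A6) Straightening} \cite{DH2,McM2}. Let $g$ be a quadratic-like map with connected Julia set, hybrid class $b$, and modulus at least $\eps$. There is a qc map $h:\C\to\C$, with dilatation bounded in terms of $\eps$, which is a hybrid conjugacy from a restriction of $g$ to $P_b:\{\GG_b<1/2\}\to\{\GG_b<1\}$. The hybrid class depends continuously on a quadratic-like map with connected Julia set. If two such maps are hybrid equivalent, and are conformally conjugate outside their filled Julia sets, then they are conformally conjugate near those sets.

\smallskip\noindent{\bf (A7) Teichm\"uller space} \cite{EM,GL}. Let $V\subset\C$ be a bounded domain. A {\it conformal structure} on $V$ is a measurable field of ellipses of bounded eccentricity. For two structures, $d_\infty(\mu,\mu')$ is the logarithm of the essential supremum of their relative dilatation.

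A qc map of $\C$ is a {\it trivial map of $V$} if it is the identity off $V$ and is isotopic to the identity through uniformly qc maps with this property. By a theorem of Earle and McMullen \cite{EM}, the quotient of the set of structures by trivial maps is the usual Teichm\"uller space of $V$. Its metric $d_T(\mu,\mu')=\inf_\psi d_\infty(\mu,\psi^*\mu')$ is complete.

Let $\QQ(V,\mu)$ be the space of integrable $\mu$-holomorphic quadratic differentials, with norm $\|q\|=\int_V|q|$. Let $\nu$ be the Beltrami differential of $\mu'$ relative to $\mu$. The Reich--Strebel inequality states that
$$e^{d_T(\mu,\mu')}\le\sup_{\|q\|=1}\int_V\frac{\bigl|1+\nu q/|q|\bigr|^2}{1-|\nu|^2}\,|q|,\qquad q\in\QQ(V,\mu).$$
For $\|\nu\|_\infty\le1/2$ it yields, with an absolute constant,
\begin{equation}\label{RS}
d_T(\mu,\mu')\le2\sup_{\|q\|=1}\Bigl|\int_V\nu q\Bigr|+O(\|\nu\|_\infty^2).
\end{equation}

\end{document}
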